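# Which rational parameter rays land? A criterion in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every rational parameter ray of the Mandelbrot set lands. We give a necessary and sufficient condition for a rational parameter ray to land in the full space of polynomials of degree d ≥ 2, and we describe the dynamics at the landing point. In every degree d ≥ 3 some rational parameter rays do not land. The condition reduces to a finite computation with angles, apart from one explicit class of portraits. There is no such exception when d−1 is prime, in particular for cubics and quartics.

## 1. Introduction

A *critical portrait* of degree d is a collection Θ = {Θ_1,…,Θ_q} of disjoint, pairwise unlinked finite subsets of ℝ/ℤ such that |Θ_i| ≥ 2, each dΘ_i is a single angle, and Σ(|Θ_i|−1) = d−1.

By Kiwi [K, Theorem 3.7], for each r > 0 there is a unique monic centered polynomial f_r of degree d with the following property: its critical points c_1(r),…,c_q(r) all have potential r, and the rays with angles in Θ_i end at c_i(r). The curve r ↦ f_r is the *parameter ray* R_Θ. It *lands* if f_r converges as r → 0, and it is *rational* if all angles of Θ are rational. For d = 2 these are the parameter rays of the Mandelbrot set.

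### Previous results

* For d = 2, every rational parameter ray lands, at a parabolic or Misiurewicz parameter whose dynamics is described by the angle. This is the landing part of the Structure Theorem of Douady and Hubbard [DH], reproved by Schleicher [S, Theorem 1.1].
* Eberlein, Mukherjee and Schleicher [EMS] proved the Structure Theorem for z^d+c, which is the case q = 1.
* In every degree, Kiwi [K] proved landing when all angles are strictly preperiodic. Gao and Zeng [GZ] extended this to portraits of non-recurrent polynomials without bounded Fatou components. They state that landing at rational portraits containing periodic angles remains unknown.
* Non-landing is known in related settings: stretching rays of real cubics (Komori and Nakane [KN]) and parameter rays of the multicorns (Inou and Mukherjee [IM]). Willumsen and Tan Lei [T] gave necessary conditions for stretching rays to land at cubics having a parabolic basin that contains both critical points.

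We treat all rational portraits in all degrees.

### New results

Let Θ be rational and put Θ* = ⋃Θ_i. Let θ_i be the unique periodic angle with d^kΘ_i = {d^kθ_i} for all large k. Let P be the union of the cycles of θ_1,…,θ_q. Call a periodic angle *critical* if its cycle meets Θ*. Critical angles belong to P.

Two angles outside Θ* are in the same *class* if no Θ_i separates them. There are d classes. Let it^±(θ) be the sequence whose k-th term, k ≥ 0, is the class of d^kθ ± ε for small ε > 0.

**Definition.**

* A *facing pair* consists of θ, θ′ ∈ P, at least one of them critical, with it^+(θ) = it^−(θ′).
* G is the subgroup of ℚ/ℤ generated by the differences θ_i−θ_k for which θ_i and θ_k lie on the same critical cycle. It acts on ℂ by the rotations z ↦ e^{2πig}z.

**Theorem A.** *A rational parameter ray R_Θ lands if and only if Θ has no facing pair and every accumulation point of R_Θ commutes with the rotations in G. Moreover:*

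*(a) If Θ has a facing pair, or if (d−1)G ≠ 0, then R_Θ does not land.*

*(b) If Θ has no facing pair, (d−1)G = 0, and Θ+g = Θ for all g ∈ G, then R_Θ lands. In particular, when G = 0 the ray lands if and only if there is no facing pair.*

*(c) If d = 2 or d−1 is prime, the sufficient condition in (b) is also necessary.*

**Theorem B.** *Suppose Θ has no facing pair. Let r_n → 0, f_{r_n} → f and c_i(r_n) → c_i. Then the ray of f at an angle θ ∈ P lands at a parabolic point if and only if θ is critical. Exactly one such ray lands through each repelling petal of f.*

*If θ_i is critical, then c_i lies in a Fatou component attracted to a parabolic cycle. Otherwise c_i is strictly preperiodic to a repelling cycle, and all rays with angles in Θ_i land at c_i.*

**Examples.**

1. If q = 1, then G = 0. A critical cycle contains exactly one angle of Θ*, so its + and − itineraries have different letter frequencies. Hence there is no facing pair. This recovers landing for the Mandelbrot and Multibrot sets.
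2. If no angle of Θ is periodic, there are no critical angles. This recovers Kiwi's landing theorem.
3. The cubic portrait {{0, 1/3}, {5/8, 23/24}} has G = 0 and no facing pair. Its ray lands.
4. The cubic portrait {{0, 1/3}, {11/18, 17/18}} has P = {0, 1/2} and it^+(1/2) = it^−(0). Its ray does not land.
5. For d ≥ 3 put θ = 1/(d²−1), Θ_1 = {θ, θ−1/d} and Θ_2 = {dθ+k/d : 0 ≤ k ≤ d−2}. Then G has order d+1, so this ray does not land.

**Scope.** Statements (a)–(c) decide landing from the angles alone, except when d−1 is composite, there is no facing pair, (d−1)G = 0, and Θ is not G-invariant. The equivalence in Theorem A holds there too, but we do not reduce its symmetry condition to combinatorics. We also do not address which rays land at a prescribed polynomial.

**Sources of ideas.** The description of limits of rays by homoclinic and heteroclinic arcs follows Petersen and Zakeri [PZ]; see also Wang [W]. The gates of Section 5 come from the parabolic implosion theory of Douady, Lavaurs and Oudkerk [O]; we prove the version we need. Deducing a rigid identity from landing is the strategy of [KN, IM].

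## 2. Standard facts

We use the following facts; see [BH, K, M, Sh].

**Parameter space.** The map r ↦ f_r is continuous. Its accumulation set as r → 0 is a nonempty connected subset of the connectedness locus, which is compact. An accumulation point has no attracting cycle, since such a cycle would persist and attract a critical point of some f_r.

**Böttcher coordinates.** Write E_r(u) = φ_r^{-1}(e^u), where φ_r is the Böttcher coordinate of f_r. It extends holomorphically to the half-plane Re u > 0 minus the slits

{t+2πiα : 0 < t ≤ r/d^k}, where d^kα ∈ Θ*, k ≥ 0.

It is injective modulo 2πi, and f_r(E_r(u)) = E_r(du). If r_n → 0 and f_{r_n} → f, then E_{r_n} converges locally uniformly to the corresponding map E of f.

The rays with angles in Θ*, together with their endpoints, cut the plane into d regions, one for each class. For α ∉ Θ*, the point E_r(t+2πiα) lies in the region of the class of α. Each region contains one component of {potential < r}, and this component is mapped conformally onto the disc {potential < dr}. Thus J(f_r) is a Cantor set whose points are determined by their itineraries.

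For monic polynomials of a fixed degree, a connected set with small image has small diameter, uniformly in the polynomial.

**Parabolic points.** Let a polynomial F fix x with multiplier 1. A *basin* will mean the immediate basin B of one attracting direction. It contains a critical point of F. It has a surjective Fatou coordinate Φ = Φ_B : B → ℂ, with Φ∘F = Φ+1. An inverse branch χ of Φ is defined on {Re ζ > R} ∪ {|Im ζ| > R} and maps the right half-plane {Re ζ > R} onto an attracting petal. If |Im ζ| > R, then χ(ζ−k) → x as k → ∞.

Each repelling petal Q has an entire parametrization Ψ = Ψ_Q, univalent on a left half-plane, with F(Ψ(ζ)) = Ψ(ζ+1). A backward orbit converging nontrivially to x eventually lies in one repelling petal.

A simple invariant curve approaching x through a petal projects to a simple essential closed curve in the corresponding cylinder ℂ/ℤ. Disjoint curves are therefore ordered vertically. "Above" means "on the left" with respect to the direction of the dynamics.

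**Julia sets.** If J(f) is connected, a periodic ray lands at a repelling or parabolic point. Finitely many rays land at that point, all of the same period. If in addition every critical point is preperiodic or attracted to a parabolic cycle, J(f) is locally connected [DH, TY]. If J(f) is connected and is not an interval, the points at which more than one ray lands have harmonic measure zero [Z].

## 3. Rescaled rays

Fix r_n → 0 such that f_n := f_{r_n} → f and c_i(r_n) → c_i. To avoid repeated subsequences, fix a free ultrafilter on ℕ. All limits in n, and the phrase "almost all n", refer to it.

Choose p, and put D = d^p, F = f^p and F_n = f_n^p, so that:

* DΘ_i = {θ_i} and Dθ_i = θ_i for all i;
* F fixes every parabolic periodic point, with multiplier 1.

An angle is *fixed* if Dθ = θ. We write U(x,ε) for a round disc, and N_ε for the union of these discs over the fixed points x of F.

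For rational α, let x_α be the landing point of the α-ray of f, and put

e_{n,α}(u) = E_{r_n}(2πiα+u), e_α(u) = E(2πiα+u).

Let κ_α = d^{-j}, where j ≥ 0 is minimal with d^jα ∈ Θ*. Put κ_α = 0 if there is no such j. Set

S = {|arg w| < π/3}, S^± = S ∩ {±Im w > 0}, Ω_α = S ∖ (0,κ_α].

For large n, the map e_{n,α} is defined on r_nΩ_α. Indeed, let M be a common denominator of α and Θ*. If β ≠ α and d^kβ ∈ Θ*, then |β−α| ≥ 1/(Md^k). So the slit at β, of length r_n/d^k, misses 2πiα+S.

By Montel's theorem we obtain holomorphic maps

ψ_α(w) = lim e_{n,α}(r_nw) on Ω_α, with f(ψ_α(w)) = ψ_{dα}(dw). (1)

A *scale* is a bounded positive sequence s = (s_n). Two sequences are identified if their ratio has a finite positive limit. Write s ≪ s′ if s_n/s′_n → 0. This orders the scales totally.

For a fixed angle θ and a scale s ≪ 1, the *rescaled limit* ψ(w) = lim e_{n,θ}(s_nw) exists on S^+ and on S^−. It exists on all of S if r ≪ s. It satisfies F(ψ(w)) = ψ(Dw) and takes values in the filled Julia set K of f.

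**Lemma 1.** *A rescaled limit is either a constant fixed by F, or a univalent map into a basin. Nonconstant limits with different angles or different scales have disjoint images. So do the restrictions to S^+ and S^− at the same angle and scale.*

*Proof.* Univalence and disjointness follow from Hurwitz's theorem. A nonconstant limit maps into an invariant bounded Fatou component. This component is not attracting. It is not a Siegel disc, because a small disc in the image of ψ is disjoint from all its forward images. ∎

**Lemma 2.** *We have F(c_i) = ψ_{θ_i}(D). If α ∈ Θ_i, then ψ_α(w) → c_i as w ↓ 1. If θ is critical, then ψ_θ is nonconstant and tends to a critical point of F as w ↓ κ_θ.*

*Proof.* The first identity is the limit of F_n(c_i(r_n)) = e_{n,θ_i}(Dr_n).

The segment e_{n,α}((r_n,wr_n]) ends at c_i(r_n). Its image under f_n converges to ψ_{dα}([d,dw]), which is small when w is near 1. Hence the segment is small. This proves the second assertion.

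By (1), ψ_θ(w) tends, as w ↓ κ_θ, to a point of f^{-j}(c_i) for some i and some j < p. If ψ_θ were constant, this would be a critical fixed point of F, which is impossible. ∎

Thus every critical point of f is preperiodic or is attracted to a parabolic cycle. Every bounded Fatou component eventually maps to a basin.

## 4. Tracks, arcs and loops

For a fixed angle θ and a sign, the *track* (θ,±) is the sequence of simple curves

γ_n(t) = e_{n,θ}(te^{±iπ/6}), 0 < t ≤ 1/D.

Different tracks are disjoint. As t → 0, γ_n(t) accumulates on a connected subset of the Cantor set J(f_n), so it converges. We call the limit the *endpoint* of the track. Its itinerary is it^±(θ).

If s ≪ 1 and t ↦ lim γ_n(s_nt), for t > 0, is nonconstant, we call this curve the *inner arc* at scale s. The limit of γ_n itself is the *outer arc*, at scale 1. Arcs are directed by increasing t and ordered by scale. They are pairwise disjoint and contain no fixed points.

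Koebe's theorem gives the following estimate, with constants depending only on D.

**(K)** Let z_k = γ_n(t_k), where t_{k+1} ≥ 2t_k and t_k ≤ D^{-2}. Then diam γ_n([t_k,Dt_k]) is comparable to |F_n(z_k)−z_k|, and the discs U(z_k, c|F_n(z_k)−z_k|) are pairwise disjoint.

Indeed, these discs lie in the univalent images of the disjoint discs U(t_ke^{±iπ/6}, t_k/10). We record three properties of a track, for small ε.

**(A1)** Each inner arc starts and ends at fixed points. The outer arc starts at x_θ.

By (K) and an area bound, the squared diameters of the fundamental segments of an inner arc are summable. Each end therefore accumulates on a connected set of fixed points. An inner arc in B ends at the parabolic point of B. For the outer arc, e_θ(u/D^k) → x_θ locally uniformly, by normality.

**(A2)** Only finitely many arcs leave N_ε. In particular, there are countably many arcs.

This follows from (K), because |F(z)−z| is bounded below outside N_ε.

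**(A3)** Suppose there are arcs at scales a ≪ b, and no arc between them leaves N_ε. Then for some T and almost all n, γ_n([Ta_n,b_n/T]) lies in one disc of N_{2ε}. If no arc below scale b leaves N_ε, the same holds for γ_n((0,b_n/T]).

To see this, choose T so that the relevant ends of the given arcs lie in N_ε. Points of the segments lying outside N_{2ε} would converge to a point of an arc, which is excluded.

A *loop* is an inner arc that starts and ends at the same point. By (A2), all but finitely many arcs of a track are loops.

Let ℓ be a loop in B, based at x, and let Δ be the Jordan domain it bounds. Since K is full, Δ ⊂ B. The map F is a homeomorphism of ∂Δ without critical points, so it is univalent on Δ. Thus the closure of Δ contains no critical point, and no fixed point except x.

The loop leaves x tangent to a repelling direction and returns tangent to the attracting direction of B. Near x, the domain Δ fills the angle between these directions on one side. That angle contains no other attracting direction, since Δ ⊂ B. It is therefore an angle between two consecutive directions. We call such angles *sepals*.

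The sepal of a loop determines whether the loop is clockwise or counterclockwise. Loops in the same sepal are nested. Loops in different sepals have disjoint interiors. We will use two further observations.

**(L1)** Consider an invariant curve, disjoint from ℓ, that approaches x through one of the two petals used by ℓ. If ℓ is counterclockwise, this curve lies in Δ exactly when it is above ℓ in that cylinder. If ℓ is clockwise, replace "above" by "below".

**(L2)** Let θ be critical. Then ψ_θ((κ_θ,∞)) lies outside every loop, and ψ_θ(Ω_θ) lies outside every loop of scale ≫ r.

The first holds because Δ is on the left of a counterclockwise loop. For the second, the sets in question are connected, are disjoint from ∂Δ, and accumulate at a critical point.

For a basin B, let P(B) be the set of θ ∈ P for which ψ_θ maps into B. For θ ∈ P(B), let Γ_θ be the projection of ψ_θ([2,∞)) to the attracting cylinder. These closed curves are disjoint.

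**Lemma 3.** *P(B) contains a critical angle. An arc in B lying above all the Γ_θ, θ ∈ P(B), is a counterclockwise loop. An arc lying below all of them is a clockwise loop.*

*Proof.* If c ∈ B is critical for F, then by (1) and Lemma 2, F²(c) ∈ ψ_θ([2,∞)) for some θ ∈ P(B). So Φ(c) lies on the lift L_θ ⊂ ℂ of Γ_θ.

Choose a homeomorphism H of ℂ that commutes with translation by 1, is the identity for large |Im ζ|, and makes all the L_θ horizontal. Put W_a = {Re H > a}. By Liouville's theorem there is a least a such that χ extends to W_a.

The equation F(χ(ζ)) = χ(ζ+1) extends χ continuously to ∂W_a. It extends χ holomorphically across every boundary point whose image is not critical. Since χ is already defined for large |Im ζ|, minimality gives ζ_0 ∈ ∂W_a such that c = χ(ζ_0) is critical. Then ζ_0 ∈ L_θ for some θ ∈ P(B).

Suppose θ is not critical. Then Φ∘ψ_θ parametrizes all of L_θ. By analytic continuation, χ∘Φ∘ψ_θ = ψ_θ along L_θ ∩ W_a. Hence c = ψ_θ(w_0) for some w_0 > 0. This contradicts the univalence of F(ψ_θ(w)) = ψ_θ(Dw).

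Now let V be the region above all the L_θ. The proper map F : B → B has no critical value whose Fatou coordinate is in V. Repeated lifting therefore extends χ to V. By Vitali's theorem, χ(ζ−k) → x on V. An arc above all the Γ_θ is the image under χ of a periodic curve in V, so it starts at x. It is counterclockwise by (L1) and (L2). The lower region is treated in the same way. ∎

**Lemma 4.** *Let C_n be either a piece of one track joining points that converge to points on two of its arcs, or the union of two tracks with a common endpoint. There is no sepal in which the loops of C_n are infinite in number and all belong to the same track.*

*Proof.* In both cases C_n is a simple curve whose two ends converge to non-fixed points. Suppose such a sepal exists, at x. Write V(C,z) for the total change of arg(·−z) along C.

Fix a small ε. By (A2) and (A3), C_n is a concatenation of boundedly many pieces. Each piece either converges in C¹ to a compact part of an arc, or lies in one disc of N_{2ε}.

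Enlarge each piece of the second kind in U(x,2ε) to a crosscut of that disc. Closing it with a boundary arc gives a Jordan curve, so the crosscut contributes at most 4π to |V|. What remains of C_n stays away from x, and either has bounded length or lies in other discs. Therefore lim V(C_n,z) is bounded uniformly over all z ≠ x that are near x and off the arcs.

Fix such a z. Repeat the decomposition with ε so small that z ∉ N_{3ε} and every arc that is not a loop leaves N_ε. Each piece of the second kind can be deformed, within its disc, so as to follow the adjacent arcs through the centre. This gives

lim V(C_n,z) = 2π Σ_{loops ℓ} wind(ℓ,z) + Σ_{other arcs α} V(α,z).

Here all arcs are oriented along C_n, and the two truncated end arcs are counted in the second sum.

Let z → x, off the arcs, within a closed cone strictly inside the sepal. The second sum is finite and stays bounded, since arcs approach x only along attracting or repelling directions. Only loops in the given sepal contribute to the first sum. They all contribute with the same sign, and the number of them surrounding z tends to infinity. This is a contradiction. ∎

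There are finitely many sepals, so we obtain:

**Corollary 5.** *Between any two arcs of a track there are only finitely many arcs.*

## 5. Passing through a parabolic point

**Lemma 6.** *Let x be parabolic and L > 0. For small ε and large n the following holds. Suppose z_j = γ_n(D^jt) ∈ U(x,ε) for 0 ≤ j ≤ N+1. For an orbit y_j = F_n^j(y_0), put*

ζ_j = (y_j−z_j)/(z_{j+1}−z_j).

*If |ζ_0| ≤ L, then y_j ∈ U(x,2ε) and ζ_j = ζ_0+O_L(ε) for 0 ≤ j ≤ N. The estimate is independent of N.*

*Proof.* Assume ζ_0 ≠ 0, and put δ_j = z_{j+1}−z_j. We have δ_j = O(ε²), and (K) gives Σ|δ_j|² = O(ε²).

Let g(a,b) = log[(F_n(a)−F_n(b))/(a−b)]. This function is symmetric and holomorphic near (x,x), with bounded derivatives. It is O(ε) on U(x,2ε)². Consider the cross-ratio

X_j = (y_j−z_j)(y_{j+1}−z_{j+1}) / [(z_{j+1}−z_j)(y_{j+1}−y_j)].

As long as |ζ_j| ≤ 2L, we have y_j ∈ U(x,2ε), and

X_j = ζ_j²(1+O_L(ε)), ζ_{j+1} = ζ_j(1+O(ε)).

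Moreover

log(X_{j+1}/X_j) = g(y_j,z_j) − g(z_{j+1},z_j) − g(y_j,y_{j+1}) + g(z_{j+1},y_{j+1}).

This is a mixed second difference of g, so it is O_L(|δ_j|²). Summing gives ζ_j² = ζ_0²(1+O_L(ε)). Consecutive ratios ζ_{j+1}/ζ_j are close to 1, so the sign of the square root is preserved. Induction on j finishes the proof. ∎

**Proposition 7 (gates).** *For each basin B at x there are a repelling petal Q = π(B) at x, integers N_n = N_n(B) → ∞, and σ ∈ ℂ such that*

F_n^{N_n} → Ψ_Q∘(Φ_B+σ) *locally uniformly on B.* (2)

*An arc in B at scale a is immediately followed on its track by an arc at scale (D^{N_n}a_n) that starts in Q. Every arc starting in Q arises in this way. The two arcs correspond under translation by σ between the cylinders.*

*Finally, π is a non-crossing bijection from the attracting to the repelling directions at x.*

*Proof.* By Lemma 3, B contains an arc α, say α(t) = lim γ_n(a_nt). By Corollary 5 there is a next arc β. Write β(t) = lim γ_n(D^{N_n}a_nt), with N_n chosen so that β(1) is defined. By (A3), β starts at x, in some petal Q.

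Put ξ = Φ(α(1)), and choose ξ′ with β(D^{-k}) = Ψ(ξ′−k) for large k. By Koebe's theorem, as k → ∞,

[χ(ξ+k+ζ)−χ(ξ+k)] / [χ(ξ+k+1)−χ(ξ+k)] → ζ

locally uniformly. The same holds with χ(ξ+k+·) replaced by Ψ(ξ′−k+·).

Let y_n → y ∈ B and ζ = Φ(y)−ξ. By (A3), Lemma 6 applies to the orbit γ_n(D^ja_n) between the times k and N_n−k, with ε → 0 as k → ∞. Hence

lim_n F_n^{N_n−k}(y_n) = Ψ(ξ′−k+ζ+o(1)) as k → ∞.

Fix l ≥ 0, apply F^{k−l}, and let k → ∞. We get F_n^{N_n−l} → Ψ∘(Φ+σ−l), where σ = ξ′−ξ. This includes (2).

Lemma 6 also shows the following. For compact X ⊂ B, for ε > 0, for large k and almost all n,

F_n^j(X) ⊂ U(x,ε) for k ≤ j ≤ N_n−k. (3)

Apply (2) and (3) to a neighbourhood of a fundamental segment of any arc in B. This proves the assertion about the next arc.

Conversely, let an arc at scale b start in Q. Choose a compact X ⊂ B such that Φ(int X)+σ covers a fundamental segment of its lift to the repelling Fatou plane. For large k and almost all n, F_n^{N_n−k}(X) then contains a fundamental segment of its track at scale b. The track is connected, so its earlier segments are obtained by applying the local inverse of F_n near x, for as long as they remain near x. By (3), they remain there until they reach F_n^k(X). Thus the track has an arc in B at scale (D^{-N_n}b_n).

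An arc has only one immediate predecessor. So π is injective, and hence bijective. For small ε, the passages of the tracks used for the different basins give disjoint crosscuts of U(x,ε). Their ends are close to the directions of B and π(B). Hence π is non-crossing. ∎

The next result shows that a single passage takes a track from the critical potential r_n to a potential of order 1.

**Proposition 8.** *For every basin B, the limit of D^{N_n(B)}r_n is finite and positive.*

*Proof.* Choose a critical angle θ_B ∈ P(B). Let α_B be the arc of the track (θ_B,+) at scale r, and let β_B be the next arc. The scale of β_B is (D^{N_n(B)}r_n), so the limit is finite. Call B *slow* if the limit is zero, and suppose a slow basin exists.

By Proposition 7, every basin containing an arc of scale ≫ r is slow. Thus, if B is slow, β_B is an inner arc in a slow basin.

Write x → x′ if an inner arc runs from x to x′ ≠ x. This relation has no cycle. Otherwise, arcs in at least two different basins would form, with their ends, a Jordan curve in K. Its interior would lie in a single Fatou component meeting all these basins.

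We can therefore choose a point x that has a slow basin and has no arrow to another point with a slow basin. Then β_B is a loop for every slow basin B at x.

Draw the directions at x on a circle, and draw the chord from B to π(B) for each basin B at x. The chords do not cross, so the faces and chords are the vertices and edges of a tree. Direct each sepal, viewed as an arc of the circle, from its repelling end to its attracting end. The boundary of each face is then a directed cycle of chords and sepals. In particular, the sepals of one face all have the same orientation.

Direct each slow edge B of the tree towards the face containing the sepal of β_B. Following directed edges in this finite tree, we reach a face Y that has a slow edge and towards which all its slow edges point. Suppose the sepals of Y are counterclockwise; the other case is symmetric.

Let ℓ be a loop of scale ≫ r in a sepal of Y. At least one exists, namely β_B for a slow edge B of Y. The loop ℓ lies in a slow basin B′ whose chord bounds Y. By (L1) and (L2), ℓ is above α_{B′}. So the successor of ℓ is above β_{B′}, which is a counterclockwise loop in a sepal of Y.

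By (L1), the successor lies inside β_{B′}. It is therefore another loop of scale ≫ r in a sepal of Y. Repeating the argument gives infinitely many arcs between ℓ and the outer arc. This contradicts Corollary 5. ∎

Suppose the ray at a fixed angle θ lands through the petal Q. Then there is a unique holomorphic function Λ_θ on Re u > 0 with

e_θ = Ψ_Q∘Λ_θ, Λ_θ(Du) = Λ_θ(u)+1.

It is obtained by applying the local inverse of Ψ_Q to e_θ(u/D^k), for large k, and adding k.

**Corollary 9.** *Let θ be a fixed angle.*

*(i) All rescaled limits at scales r ≪ s ≪ 1 are constant.*

*(ii) ψ_θ maps into B if and only if the θ-ray lands through π(B). In that case, with t = lim D^{N_n(B)}r_n,*

Φ_B(ψ_θ(w))+σ = Λ_θ(tw). (4)

*(iii) If ψ_θ is constant, then x_θ is repelling and the tracks of θ have no inner arcs.*

*(iv) If d^jα = θ for some j ≥ 0, then ψ_α(w) → x_α as w → +∞.*

*Proof.* A nonconstant limit in (i) would lie in a slow basin. Part (ii) follows from Propositions 7 and 8, applied to the arc at scale r and the outer arc. Equation (4) follows from (2).

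In (iii), x_θ is not parabolic, by (ii). The local inverse of F_n maps a small disc about x_θ into itself. So the whole track below some fixed potential lies in that disc, and the disc can be taken arbitrarily small.

For (iv), part (i) and the argument for (A3) show that e_{n,θ}([Tr_n,1/T]) has small diameter, for large T and almost all n. The same then holds for its lift by f_n^j along the α-ray. The ends of this lift converge to ψ_α(T/d^j) and e_α(1/(Td^j)). Let T → ∞. ∎

## 6. Facing pairs

**Proposition 10.** *Θ has no facing pair if and only if P(B) is a single angle for every basin B.*

*Proof.* Suppose |P(B)| ≥ 2. By Lemma 3 there are adjacent curves Γ_θ and Γ_{θ′}, with the second above the first and at least one of the two angles critical. The images of ψ_θ(S^+) and ψ_{θ′}(S^−) in the cylinder lie in the open annulus between these curves.

Choose a path η in the attracting petal that projects into this annulus and joins ψ_θ(w) to ψ_{θ′}(w′), where w ∈ S^+ and w′ ∈ S^−. Choose paths η_n → η joining e_{n,θ}(r_nw) to e_{n,θ′}(r_nw′).

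Suppose that for some 0 ≤ j < p and almost all n, f_n^j(η_n) meets the boundary of one of the d regions of Section 2. Then F_n²(η_n) contains a point e_{n,θ″}(t_n), with θ″ ∈ P, t_n ≥ 2r_n and t_n → 0. Its limit lies in B. By Corollary 9(i), the limit lies on ψ_{θ″}([2,∞)). This is impossible, since F²(η) projects into the annulus.

Hence the two ends of η_n have the same first p symbols. For large n these are the first p symbols of it^+(θ) and it^−(θ′). Both sequences are p-periodic, so θ, θ′ is a facing pair.

Conversely, suppose each P(B) is a single angle. That angle is critical by Lemma 3. If θ ∈ P is not critical, then ψ_θ is constant, so the tracks of θ have no inner arcs.

Let θ be critical. The arc of (θ,+) at scale r lies above Γ_θ, so it is a counterclockwise loop by Lemma 3. Any counterclockwise loop starts in some petal π(B′), where P(B′) = {θ″}, say. The θ″-ray is outside the loop, hence below it. By (4) and Proposition 7, the preceding arc lies in B′ above Γ_{θ″}. It is again a counterclockwise loop.

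Thus (θ,+) has an infinite descending chain of consecutive counterclockwise loops. By Corollaries 5 and 9(i), these are all its inner arcs. Likewise, the inner arcs of (θ,−) are infinitely many clockwise loops.

If θ, θ′ were a facing pair, the tracks (θ,+) and (θ′,−) would have a common endpoint. The first has only counterclockwise loops, the second has only clockwise loops, and at least one has infinitely many. This contradicts Lemma 4. ∎

**Proof of Theorem B.** By Lemmas 2 and 3 and Proposition 10, an angle θ ∈ P has nonconstant ψ_θ exactly when it is critical, and the critical angles correspond bijectively to the basins. Corollary 9(ii) gives the assertions about parabolic points and petals.

If θ_i is critical, then F(c_i) = ψ_{θ_i}(D) lies in a basin. Otherwise ψ_α is constant for every α ∈ Θ_i, by (1). Lemma 2 and Corollary 9(iv) show that this constant equals both c_i and x_α. Its image under F is the repelling fixed point x_{θ_i}. Finally, c_i is not periodic, since f has no attracting cycle. ∎

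## 7. Rigidity and symmetry

**Lemma 11.** *Let the rays at fixed angles θ and θ′ land through the same repelling petal Q. Let λ = d^m with m ≥ 0, and suppose*

Λ_{θ′}(λu) = Λ_θ(u)+τ

*for a constant τ. Then θ′ = θ, and f commutes with the rotation by the angle θ−λθ.*

*Proof.* Let A be the basin of infinity and φ its Böttcher coordinate. Put ρ = e^{2πi(θ′−λθ)} and

h = φ^{-1}∘(ρφ^λ) : A → A.

Since ρ^D = ρ, the map h commutes with F. By hypothesis,

h(e_θ(u)) = e_{θ′}(λu) = Ψ(Λ_θ(u)+τ). (5)

We show that h extends to a polynomial.

*Step 1: extension near one point of J = J(f).* The set J is locally connected, so e_θ extends continuously to Re u ≥ 0. Only finitely many rays land at x_θ. For each u ≠ 0 in the closed half-plane, the backward orbit e_θ(u/D^k) therefore converges nontrivially to x_θ. By connectedness it does so through Q. Hence Λ_θ extends continuously to these u.

Since f has a bounded Fatou component, J is not an interval. By Zdunik's theorem we can choose a small imaginary u_0 such that only one ray lands at z_0 = e_θ(u_0), and such that Λ_θ(u_0) lies in the half-plane where Ψ is univalent. Every point of A near z_0 is then of the form e_θ(u) with u near u_0. By (5), z ↦ Ψ(Ψ^{-1}(z)+τ) extends h to a neighbourhood U of z_0.

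*Step 2: extension near all of J.* Given z ∈ J, choose z′ ∈ U and k with F^k(z′) = z. Near z′, the map F^k is a cyclic branched covering. On A we have F^k∘h = h∘F^k. By the identity theorem, F^k∘h is invariant under the local deck group. It therefore descends to an extension of h near z.

These local extensions are compatible, because A accumulates at every point of J. We obtain h on an open set O containing A ∪ J.

*Step 3: extension to ℂ.* Let Z be a union of small disjoint closed discs about the parabolic points, whose doubles are disjoint and lie in O. The set ℂ∖O is compact in the interior of K, so F^k(ℂ∖O) ⊂ Z for large k.

All branches of F^k∘h∘F^{-k} can thus be continued over the connected set ℂ∖Z, away from finitely many critical values. They coincide on A∖Z, hence everywhere. The critical values are removable singularities. The resulting function agrees with h on an annulus around each disc of Z, since that annulus meets A. So h extends to an entire function. By its growth, it is a polynomial.

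*Step 4: conclusion.* Equation (5) now gives h(Ψ(ζ)) = Ψ(ζ+τ) on ℂ. Also h maps external rays onto external rays. Therefore translation by τ maps the finite set of closed curves defined by the rays landing through Q into itself. It is injective and preserves their vertical order, so it fixes each of them. Hence θ′ = θ.

Since f is centered, φ^{-1}(ρφ(z)) = ρz+O(1/z). The polynomial h−ρf^m therefore tends to 0 at infinity, and so vanishes. It follows that φ(ρz) = ρφ(z), and hence f(ρz) = ρ^d f(z).

Suppose ρ ≠ 1. Its order is prime to d, so ρ^d ≠ 1 and f(0) = 0. There is no attracting cycle, so f′(0) ≠ 0. Differentiating at 0 gives ρ^d = ρ. ∎

**Lemma 12.** *Let θ be critical, and suppose d^mθ = θ+g with m ≥ 1. If f commutes with the rotation ρ = e^{2πig}, then ψ_{θ+g} = ρψ_θ on (1,∞).*

*Proof.* We have ρ^{d−1} = 1. The polynomial h = ρ^{-1}f^m commutes with F and satisfies

h(e_θ(u)) = e_θ(d^mu), h^{p(d−1)} = F^{m(d−1)}.

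So h fixes x_θ, and h′(x_θ) is a root of unity. Since h preserves the tangent direction of the ray, h′(x_θ) = 1. By uniqueness of Fatou coordinates, h acts as a translation in each Fatou coordinate at x_θ. The second identity shows that the translation is by m/p.

Thus Λ_θ(d^mu) = Λ_θ(u)+m/p. By (4), Φ(ψ_θ(d^mw)) = Φ(h(ψ_θ(w))). For large w both arguments of Φ lie in a petal on which Φ is injective. Hence

ψ_θ(d^mw) = h(ψ_θ(w)) = ρ^{-1}ψ_{θ+g}(d^mw).

Analytic continuation completes the proof. ∎

## 8. Proof of Theorem A

### Necessity

Suppose R_Θ lands at f. For each t ∈ (0,1], apply the preceding sections to r_n = tD^{-n}. The polynomial f and the functions Φ_B and Λ_θ do not depend on t. By Proposition 8, N_n(B)−n is constant for almost all n. So (4) holds with this t, after changing σ by an integer.

Suppose θ = d^jθ_i and θ′ = d^{j′}θ_k both lie in P(B), where j ≤ j′. By (1) and Lemma 2, ψ_θ(d^jD) = f^j(F(c_i)), and similarly for θ′. Subtracting two instances of (4) eliminates σ:

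Λ_{θ′}(td^{j′}D) − Λ_θ(td^jD) = Φ_B(f^{j′}(F(c_k))) − Φ_B(f^j(F(c_i))). (6)

There are only countably many choices of the basin, the indices and the critical points. If an equation (6) holds for each t, one choice occurs for uncountably many t. The identity theorem then gives the hypothesis of Lemma 11, with m = j′−j.

If there is a facing pair, Proposition 10 provides (6) for every t, with θ ≠ θ′. This contradicts Lemma 11.

If θ_k = d^mθ_i is critical, we get (6) for every t by representing this one angle both as θ_k and as d^mθ_i. By Lemma 11, f commutes with the rotation by

θ_k − d^mθ_k = d^m(θ_i−θ_k).

The order of θ_i−θ_k is prime to d, so this angle generates the same group as θ_i−θ_k. Thus f commutes with G.

### Sufficiency

Suppose there is no facing pair and every accumulation point commutes with G. The accumulation set is connected, so it suffices to show that it is countable.

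Let f be an accumulation point. Suppose c_i and c_k are attracted to the same cycle of basins. By (1) and Proposition 10, θ_i and θ_k lie on the same critical cycle. Lemmas 2 and 12 give F(c_k) = ρF(c_i) for a rotation ρ in G.

Call z and z′ *equivalent* if f^a(z) = ρf^b(z′) for some a, b ≥ 0 and some rotation ρ in G. Let ν be the number of orbits of basins under f and G together. Rotations in G permute the critical points. So the previous paragraph shows that the non-preperiodic critical points form exactly ν equivalence classes.

Consider all monic centered polynomials f̃ of degree d that commute with G, with their critical points and finitely many further distinct points marked, subject to the following conditions.

* The marked critical points satisfy the same relations as those of f. We impose one relation for each preperiodic critical point and one for each equivalent pair.
* The further points are permuted by f̃ and G in the same way as the parabolic points of f. They have the same multiplicities as fixed points of the p-th iterate.
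* Each map ρf̃^a, 0 ≤ a < p, that fixes one of these points has the same derivative there as the corresponding map for f. These derivatives are roots of unity.

These polynomials form a constructible set containing f. The last two conditions determine the number of orbits of attracting directions under f̃ and G, so this number is ν.

Each such orbit attracts a non-preperiodic critical point, and different orbits attract inequivalent ones. Hence each of the ν prescribed classes contains a point with bounded orbit. All critical orbits of f̃ are therefore bounded.

The constructible set thus lies in the compact connectedness locus. A bounded constructible subset of ℂ^{d−1} is finite. There are only countably many systems of conditions of the above kind, so the accumulation set is countable.

### Statements (a) and (b)

A monic polynomial of degree d can commute with a rotation ρ only if ρ^{d−1} = 1. This gives (a).

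If (d−1)g = 0, conjugating f_r by the rotation e^{2πig} gives a monic centered polynomial with portrait Θ+g. If also Θ+g = Θ, the uniqueness of f_r shows that f_r commutes with this rotation. So does every accumulation point. This gives (b).

### Statement (c)

Suppose R_Θ lands at f. By (a), there is no facing pair and (d−1)G = 0. It remains to prove that Θ is G-invariant. We may assume G ≠ 0, so that d−1 is prime.

Some critical cycle satisfies d^mθ = θ+g, with g of order d−1. Since dg = g, this relation holds for every angle θ of the cycle. Put ρ = e^{2πig}.

Since f commutes with ρ, we have f(z) = z^d+az, and a ≠ 0. Its d−1 critical points are simple and form one orbit under ρ. Thus each Θ_i is a pair, and the c_i are distinct. Number the pairs so that Θ_1 = {α,α′}, with α on the cycle. Then c_1, and hence every critical point, lies in the Fatou set.

For every integer k, Lemma 12 gives

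ψ_{α+kg} = ρ^kψ_α, ψ_{dα+kg} = ρ^kψ_{dα}.

By (1), ψ_{α′+kg} and ρ^kψ_{α′} have the same composition with f. By Corollary 9(iv), both tend to ρ^kx_{α′} as w → +∞. This point lies in J, so it is not critical. Hence the two functions coincide.

For each β ∈ Θ_1+kg we conclude that ψ_β(w) → ρ^kc_1 as w ↓ 1. If β were not in Θ*, then ψ_β would be holomorphic near 1 and would take a critical point as its value there. This contradicts the univalence of f(ψ_β(w)) = ψ_{dβ}(dw).

So β ∈ Θ*. By Lemma 2, β belongs to the unique Θ_i with c_i = ρ^kc_1. Therefore Θ = {Θ_1+kg : 0 ≤ k < d−1}, which is G-invariant. ∎
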